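\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tp}{^{\mathsf T}}

\title{Almost all monic hyperelliptic curves\\ have no integer points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Variants of Lehmer's conjecture lead to integer points on curves $y^2=f(x)$ with $f$ monic of odd degree, and a typical such curve is expected to have none. We prove this expectation unconditionally for the family of all monic polynomials of any fixed degree $n\geq 5$. Among those of height at most $H$, the proportion for which $y^2=f(x)$ has an integer solution is $O(H^{-1/22+\eps})$. In particular, in every genus $g\geq 2$, $100\%$ of odd degree hyperelliptic curves have no integer points. The proof combines $2$-descent with an auxiliary polynomial that is shared by many different curves. It does not reach the thin subfamily $y^2=x^{11}+\alpha$ attached to Ramanujan's $\tau$-function.
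\end{abstract}

\section{Introduction}

\subsection{Variants of Lehmer's conjecture}

Lehmer asked whether Ramanujan's function $\tau(n)$ ever takes the value $0$. Chapter 8 of Craig's thesis \cite{Cra}, which is joint work with Balakrishnan, Ono and Tsai \cite{BCOT}, asks the same question for an odd value $\alpha$. The Hecke relations convert it into a problem about curves. For instance, if $\tau(p^2)=\alpha$, then $(p,\tau(p))$ is an integer point on
\begin{equation}\label{tau curve}
y^2=x^{11}+\alpha .
\end{equation}
A newform of weight $2k$ with integer coefficients leads in the same way to $y^2=x^{2k-1}+\alpha$. These authors rule out many small primes by finding all integer points on such curves, and they record the belief that almost every prime is omitted. Xiong \cite{Xio} has shown that the prime values of $|\tau(n)|$ have upper density at most $2/11$ in the primes. Angdinata et al.\ \cite{Ang} obtain density zero from the $abc$ conjecture.

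Behind this belief is the principle that a typical hyperelliptic curve has no integer points at all. The difficulty in proving it comes from very large points. Counting arguments reach points whose size is a small power of the coefficients, while Baker's method only bounds the points by the exponential of such a power. The $abc$ conjecture is used in \cite{Ang} to fill this gap, as it is in the work of Chan and Koymans \cite{CK} on elliptic curves ordered by discriminant. In this paper we fill the gap unconditionally for the family of all monic polynomials.

\subsection{Integer points on hyperelliptic curves}

For an integer $n$ and a real number $H\geq 2$, we define
\begin{align*}
\F_n(H)&:=\{x^n+c_1x^{n-1}+\dots+c_n\in\ZZ[x] : |c_i|\leq H^i\},\\
\E_n(H)&:=\{f\in\F_n(H) : y^2=f(x)\text{ has a solution }(x,y)\in\ZZ^2\}.
\end{align*}
For $n=2g+1$, this is the standard ordering of odd degree hyperelliptic curves of genus $g$ by height.

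Bhargava and Gross \cite{BG} computed the average size of the $2$-Selmer groups of the Jacobians of these curves. From this and Chabauty's method, Poonen and Stoll \cite{PS} deduced that for $g\geq3$ a positive proportion of the curves have no affine rational point, and that this proportion tends to $1$ as $g\to\infty$. Shankar and Wang \cite{SW} proved analogous results in even degree. The proportion is expected to equal $1$ for each fixed $g\geq2$. In this direction, Laga and Thorne \cite{LT} showed that almost all of the odd degree Jacobians have no nontrivial rational points of small height. We prove the expected statement for integer points of every size, with a power saving.

\begin{theorem}\label{Main}
Let $n\geq5$ and $\eps>0$. Then we have
\[
\frac{\#\E_n(H)}{\#\F_n(H)}\ll_{n,\eps}H^{-\frac1{22}+\eps}.
\]
\end{theorem}

The same holds in the normalization of Bhargava and Gross.

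\begin{corollary}\label{Trace zero}
Let $g\geq2$. Among the curves $y^2=x^{2g+1}+c_2x^{2g-1}+\dots+c_{2g+1}$ with $c_i\in\ZZ$ and $|c_i|\leq H^i$, the proportion having an integer point is $O_g(H^{-1/23})$.
\end{corollary}

We also obtain, for a typical polynomial in place of $x^{11}$, the behavior predicted for \eqref{tau curve}.

\begin{corollary}\label{Omitted}
Let $n\geq5$. For all $f\in\F_n(H)$ outside a subset of proportion $O_n(H^{-1/46})$, at most $H^{n-1/46}$ integers $\alpha$ with $|\alpha|\leq H^n$ have the form $y^2-f(x)$ with $x,y\in\ZZ$. In particular, for these $f$ the values $|y^2-f(x)|$ miss almost all primes up to $H^n$.
\end{corollary}

\begin{remark}
Three comments may clarify the scope of these results.
\begin{enumerate}
\item The curves \eqref{tau curve} make up a proportion of about $H^{-55}$ of $\F_{11}(H)$, which is far below our error term. We therefore do \emph{not} prove that $\tau(n)$ misses almost all primes.
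\item Taking $c_n$ to be a square shows that the proportion in Theorem \ref{Main} is $\gg H^{-n/2}$. Thus a power saving is the right kind of bound. We have not optimized the exponent.
\item Congruences cannot prove Theorem \ref{Main}. For odd $n$, Weil's bound gives points over $\ZZ_p$ for all $p>p_0(n)$, and the conditions $c_n\equiv1\pmod{8p}$ give them for $p\leq p_0(n)$. So a positive proportion of the curves have integral points everywhere locally. By Theorem \ref{Main}, almost all of these violate the integral Hasse principle.
\end{enumerate}
\end{remark}

We now outline the proof. After some preliminaries in Section \ref{S2}, we use $2$-descent in Section \ref{S3} to attach to an integer point a pair of symmetric matrices $(A,B)$. Their entries are small, however large the point is. The point becomes an integer vector that is extremely close to an algebraic direction determined by $(A,B)$. In Section \ref{S4} we vary one entry of $B$, which moves $f$ in a pencil $f+th$.

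The main step is in Section \ref{S5}. There we build a single linear form, with coefficients in $\ZZ[t]$, which annihilates the vectors coming from many different curves of the pencil. In Section \ref{S6} we show that this can happen for only a few $t$. Sections \ref{S7} and \ref{S8} deduce the results above.

The descent is that of Bhargava and Gross \cite{BG} (see also Wood \cite{Woo}), and the Euclidean structure used to reduce it is the reduction covariant of Laga and Thorne \cite{LT}. Auxiliary polynomials on short intervals go back to Bombieri and Pila \cite{BP}. In our setting the degree must grow with the size of the points, and it may far exceed the number of points. We compensate by proving vanishing to high order, in the spirit of the theory of $G$-functions \cite{Bom}.

\section{Background}\label{S2}

We fix $n\geq5$ and put $m:=n(n+1)/2$, so that $\#\F_n(H)\asymp H^m$. Implied constants may depend on $n$, on $\eps$, and on a degree bound $d$ when one is present. We always assume that $H$ is sufficiently large. The roots of any $f\in\F_n(H)$ have absolute value less than $2H$.

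\subsection{Classical facts}

The first result we need comes from Baker's method.

\begin{theorem}[{\cite[Theorem 2.2]{BEG}}]\label{Baker}
There is a constant $C=C(n)$ such that if $f\in\F_n(H)$ has distinct roots and $y^2=f(x)$ with $x,y\in\ZZ$, then $|x|\leq\exp(H^C)$.
\end{theorem}

The second is the determinant method in a lopsided box.

\begin{theorem}[{\cite[Theorem 1]{BHB}; see also \cite[Theorem 15]{HB}}]\label{Boxes}
Let $\Phi\in\ZZ[t,x]$ be absolutely irreducible of degree at most $d$, and let $2\leq L\leq Q$. Let $M$ be the maximum of $L^iQ^j$ over the monomials $t^ix^j$ occurring in $\Phi$. Then the number of integer zeros of $\Phi$ with $|t|\leq L$ and $|x|\leq Q$ is
\[
\ll_{d,\eps}Q^\eps\exp\left(\frac{\log L\,\log Q}{\log M}\right).
\]
\end{theorem}

\begin{lemma}\label{Curves}
Let $\Phi\in\QQ[t,x]$ be irreducible over $\QQ$ of degree at most $d$. Suppose that $\Phi$ is not a constant multiple of $x-X(t)$ with $X\in\QQ[t]$, and let $2\leq L\leq Q$. Then there are $O(L^{1/2}Q^\eps)$ integers $|t|\leq L$ for which $\Phi(t,x)=0$ has an integer solution with $|x|\leq Q$.
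\end{lemma}

\begin{proof}
We scale $\Phi$ to have coprime integer coefficients. If $\Phi$ does not involve $x$, or is not absolutely irreducible, then there are $O(1)$ values of $t$. Otherwise, if $\deg_x\Phi\geq2$, then Theorem \ref{Boxes} applies with $M\geq Q^2$.

It remains to treat $\Phi=G_1(t)x-G_0(t)$, where $G_0,G_1$ are coprime and $G_1$ is nonconstant. We may assume that $\Phi$ has more than $d^2$ integer zeros in the box. By B\'ezout's theorem these zeros determine $\Phi$ up to a scalar among polynomials of no larger degree. By Cramer's rule, its coefficients therefore have size $Q^{O(1)}$. At each zero, $G_1(t)$ divides the nonzero resultant of $G_0$ and $G_1$, and the divisor bound leaves $O(Q^\eps)$ values of $t$.
\end{proof}

We also use the following consequence of the Pl\"ucker formula.

\begin{lemma}\label{Plucker}
Let $S$ be a compact connected Riemann surface of genus $\gamma$. Let $W$ be a space of meromorphic functions on $S$ of dimension $r\geq1$, with poles bounded by an effective divisor of degree $e$. If $\nu\geq2r$, then there are at most $2(re+r^2\gamma)/\nu$ points at which some nonzero element of $W$ vanishes to order at least $\nu$.
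\end{lemma}

\begin{proof}
The ramification weights of the linear series defined by $W$ are nonnegative, and they add up to $re+r(r-1)(\gamma-1)$. Each point in question has weight at least $\nu-r+1\geq\nu/2$.
\end{proof}

\subsection{Elementary reductions}

\begin{definition}
A polynomial $f\in\F_n(H)$ is \emph{good} if it is irreducible over $\QQ$ and any two of its roots are at distance at least $H^{39/40}$. An integer $x_0$ is \emph{large} if $|x_0|\geq H^{n-1/2}$.
\end{definition}

\begin{lemma}\label{Reductions}
All but $O(H^{m-1/20})$ polynomials $f\in\F_n(H)$ are good and have the property that $x_0$ is large for every integer solution of $y_0^2=f(x_0)$.
\end{lemma}

\begin{proof}
There are $O(H^{k(k+1)/2})$ monic integer polynomials of degree $k$ with all roots less than $2H$ in absolute value. Hence $O(H^{m-k(n-k)})$ polynomials $f$ have a factor of degree $k$, for $0<k<n$.

For the other conditions we fix $c_1,\dots,c_{n-1}$, and so also $f'$, and we count the values of $c_n$. Suppose that two roots of $f$ are within $H^{39/40}$ of each other. By the Grace--Heawood theorem \cite[\S23]{Mar}, $f'$ has a zero $\zeta$ within $O(H^{39/40})$ of both. Then $f(\zeta)\ll H^{n-1/20}$, which leaves $O(H^{n-1/20})$ values of $c_n$.

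Next we fix $x_0$. As $c_n$ varies, $f(x_0)$ stays in an interval of length $2H^n$. This interval contains $O(H^{n/2})$ squares, and it contains $O(H^n|x_0|^{-n/2}+1)$ squares if $|x_0|>4H$. The sum over $|x_0|<H^{n-1/2}$ is $O(H^{n/2+1}+H^{n-1/2})$, which is acceptable.
\end{proof}

\section{Descent and symmetric matrices}\label{S3}

In this section we replace integer points by pairs of matrices, and we count these pairs. A \emph{shape} is a tuple $\mu=(\mu_1,\dots,\mu_n)$ of numbers in $2^{\ZZ}$ such that
\[
\mu_1\leq\dots\leq\mu_n,\qquad 1\leq\mu_1\cdots\mu_n\leq C_0.
\]
Here $C_0=C_0(n)$ is a sufficiently large constant.

\begin{definition}\label{Model}
Let $f$ be good with roots $\theta_1,\dots,\theta_n$, and let $x_0$ be an integer for which $f(x_0)$ is a square. A \emph{$\mu$-model} of $(f,x_0)$ is a pair $(A,B)$ of symmetric $n\times n$ integer matrices with $\det A=\pm1$, for which there is a complex matrix $U$ with the following properties.
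\begin{enumerate}
\item We have $A=U\tp U$ and $B=U\tp\diag(\theta_1,\dots,\theta_n)U$.
\item The $j$th column of $U$ has Euclidean length at most $n\mu_j$.
\item We have $U^{-1}z\in\ZZ^n$ for some $z\in\CC^n$ with $z_i^2=(x_0-\theta_i)/f'(\theta_i)$.
\end{enumerate}
We say that $(A,B)$ is \emph{$\mu$-exceptional} if it is a $\mu$-model of some $(f,x_0)$ with $x_0$ large.
\end{definition}

A model determines $f$, because $\det(xA-B)=\det(A)f(x)$. Every $\mu$-model lies in the set $\B_\mu$ of pairs of symmetric integer matrices satisfying
\begin{equation}\label{Box}
|A_{ij}|\leq n^2\mu_i\mu_j,\qquad |B_{ij}|\leq2n^2H\mu_i\mu_j .
\end{equation}
The matrix $U\diag(\mu)^{-1}$ has bounded entries and determinant of absolute value at least $1/C_0$. Its inverse is thus bounded, and so
\begin{equation}\label{Inverse}
(U^{-1})_{ji}\ll\mu_j^{-1}.
\end{equation}

\begin{lemma}\label{Existence}
Let $f$ be good, and let $y_0^2=f(x_0)$ with $x_0,y_0\in\ZZ$. Then there is a shape $\mu$ such that $(f,x_0)$ has at least $\prod_{i<j}\mu_j/\mu_i$ different $\mu$-models.
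\end{lemma}

\begin{proof}
Let $K=\QQ(\theta)$ with $f(\theta)=0$, and put $\beta:=x_0-\theta$. We have $y_0\neq0$ and $y_0^2=\beta q(\theta)$, where $q\in\ZZ[x]$ is monic of degree $n-1$. It follows that the lattice $\Lambda\subset K$ with basis
\[
y_0,\ \beta,\ \beta\theta,\ \dots,\ \beta\theta^{n-2}
\]
is stable under multiplication by $\theta$. Define
\[
\langle u,v\rangle:=\operatorname{Tr}_{K/\QQ}\left(\frac{uv}{\beta f'(\theta)}\right).
\]
By Euler's formula, this is the coefficient of $\theta^{n-1}$ in $uv/\beta$. Thus $\langle y_0,y_0\rangle=1$, and $\langle y_0,\beta\theta^j\rangle=0$ for $j\leq n-2$. Moreover $\langle\beta\theta^i,\beta\theta^j\rangle$ is an integer, equal to $0$ if $i+j<n-2$ and to $-1$ if $i+j=n-2$. Hence the form is integral and unimodular on $\Lambda$.

Write $u_i$ for the image of $u\in K$ under $\theta\mapsto\theta_i$. After choosing square roots, we define $\iota:K\to\CC^n$ by $\iota(u)_i:=u_i/\sqrt{\beta_if'(\theta_i)}$. Given a basis $b_1,\dots,b_n$ of $\Lambda$, let $U$ have columns $\iota(b_j)$. Then property (1) holds with $A_{jk}=\langle b_j,b_k\rangle$ and $B_{jk}=\langle b_j,\theta b_k\rangle$, and property (3) holds with $z=\iota(\beta)$.

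Complex conjugation permutes the roots, so the matrix $\overline U{}\tp U$ is real. Its determinant is $1$. Therefore $\Lambda$ has covolume $1$ for the Euclidean norm $\|u\|:=|\iota(u)|$. We take $b_1,\dots,b_n$ to be a Minkowski reduced basis, and we let $\mu_j$ be the least power of $2$ with $\mu_j\geq\|b_j\|$. Then $\mu$ is a shape. Each of the $\prod_{i<j}\mu_j/\mu_i$ bases
\[
b_j':=b_j+\sum_{i<j}k_{ij}b_i,\qquad k_{ij}\in\ZZ,\quad 0\leq k_{ij}<\mu_j/\mu_i,
\]
satisfies $\|b_j'\|\leq n\mu_j$, and so gives a $\mu$-model.

Suppose that two of these bases give the same pair $(A,B)$. The linear map taking one basis to the other preserves the form and commutes with $\theta$. It is therefore multiplication by some $\kappa\in K$ with $\kappa^2=1$. Since it fixes $b_1$, it is the identity.
\end{proof}

\begin{lemma}\label{Count}
There are $O((\log H)^n)$ shapes $\mu$ for which a $\mu$-model exists. Each of them satisfies $\mu_1\mu_n\asymp1$, $\ 1\leq\mu_n\ll H^n$, and
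\[
\#\B_\mu\ll H^m\prod_{i<j}\frac{\mu_j}{\mu_i}.
\]
\end{lemma}

\begin{proof}
Let $(A,B)$ be a $\mu$-model. If $n^2\mu_i\mu_{n+1-i}<1$, then $A$ has an $i\times(n+1-i)$ block of zeros, and so is singular. Hence $\mu_i\mu_{n+1-i}\gg1$ for all $i$. Since the product of the $\mu_i$ is bounded, we get
\begin{equation}\label{Duality}
\mu_i\mu_{n+1-i}\asymp1 .
\end{equation}
The integer matrix $A^{-1}B=U^{-1}\diag(\theta_i)U$ has $(k,l)$ entry $O(H\mu_l/\mu_k)$ by \eqref{Inverse}. Its characteristic polynomial is irreducible, so it is not block triangular. Thus
\begin{equation}\label{Gaps}
\mu_{i+1}\ll H\mu_i .
\end{equation}
This proves everything except the bound for $\#\B_\mu$.

Write $[u]:=\max(1,u)$, so that $[u]=u[u^{-1}]$. We have $\prod_{i\leq j}\mu_i\mu_j\asymp1$. By \eqref{Duality}, the number of choices for $B$ is
\[
\ll\prod_{i\leq j}[H\mu_i\mu_j]\asymp H^m\prod_{i\leq j}\left[\frac1{H\mu_i\mu_j}\right]\asymp H^m\prod_{i\leq j}\left[\frac{\mu_i\mu_j}H\right]\ll H^m\prod_{i<j}[\mu_i\mu_j].
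\]
In the last step the factors with $i=1$ are bounded, and for $i\geq2$ we used \eqref{Gaps} to replace $\mu_i/H$ by $\mu_{i-1}$. There are $O(\prod_{i\leq j}[\mu_i\mu_j])$ choices for $A$. Using \eqref{Duality} once more, we find that
\[
\#\B_\mu\ll H^m\prod_{i,j}[\mu_i\mu_j]\asymp H^m\prod_{i,j}\left[\frac{\mu_j}{\mu_i}\right]=H^m\prod_{i<j}\frac{\mu_j}{\mu_i}.\qedhere
\]
\end{proof}

By these two lemmas, it will be enough to show that the $\mu$-exceptional pairs form a small proportion of $\B_\mu$.

\section{Pencils of curves}\label{S4}

\subsection{Varying one entry}

Let $(A,B)$ be a $\mu$-model with polynomial $f$. We write $B_t$ for the matrix obtained by adding $t$ to the entry $B_{nn}$. Let $a(x)\in\ZZ[x]^n$ be the last column of the adjugate $\adj(xA-B)$, and put
\[
h(x):=-\det(A)\,a_n(x),\qquad f_t(x):=f(x)+th(x).
\]
The vector $a(x)$ does not involve $B_{nn}$. The polynomial $h$ has degree less than $n$, and it does not involve the last row or column of $B$. We have $\det(xA-B_t)=\det(A)f_t(x)$.

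Suppose that $f_t$ has distinct roots. For each root $\theta$ there is a vector $w\in\CC^n$, unique up to sign, such that
\begin{equation}\label{Eigen}
B_tw=\theta Aw,\qquad w\tp Aw=\frac1{f_t'(\theta)}.
\end{equation}
The vectors belonging to the $n$ roots form a basis that is orthogonal with respect to $A$.

\begin{lemma}\label{Minor}
With this notation, the following statements hold.
\begin{enumerate}
\item The polynomial $h$ is nonzero and coprime to $f$. The vector in \eqref{Eigen} is
\begin{equation}\label{Formula}
w=\pm\frac{a(\theta)}{f_t'(\theta)\sqrt{-h(\theta)}}.
\end{equation}
\item We have $h(z)\ll H^{n-1}$ for $|z|\leq2H$, and $h$ has no large integer root.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $\adj(\theta A-B_t)$ is a multiple of $ww\tp$, and the trace of its product with $A$ is $\det(A)f_t'(\theta)$. Hence it equals $\det(A)f_t'(\theta)^2ww\tp$. In particular, $-h(\theta)$ is the square of $f_t'(\theta)$ times the square of the last coordinate of $w$. The eigenvectors span $\CC^n$, so $h\neq0$. Since $f$ is irreducible, $h$ is coprime to $f$, and so to every $f_t$. Reading off the last column of the adjugate gives \eqref{Formula}.

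Up to sign, $h(z)$ is the leading minor of $zA-B$ of order $n-1$. For $|z|\leq 2H$ it is $O(H^{n-1}\mu_n^{-2})$ by \eqref{Box}. So the coefficients of $h$ are $O(H^{n-1})$. A nonzero integer root divides one of the nonzero coefficients, which proves (2).
\end{proof}

\subsection{Special pencils}

Our argument will fail on certain pencils, and we now show that they are rare.

\begin{definition}\label{Special}
Let $d\geq1$. Let $f\in\CC[x]$ be monic of degree $n$, and let $h\in\CC[x]$ be nonzero of degree less than $n$. We call $(f,h)$ \emph{$d$-special} if one of the following holds.
\begin{enumerate}
\item[(S1)] The locus $f(x)/h(x)=f(x')/h(x')$ in $\Omega:=\{(x,x')\in\CC^2: x\neq x',\ h(x)h(x')\neq0\}$ is not irreducible.
\item[(S2)] There are $X,Y\in\CC[t]$ with $1\leq\deg X\leq d$ and $Y^2=f(X)+th(X)$.
\end{enumerate}
A model $(A,B)$ is $d$-special if its pair $(f,h)$ is.
\end{definition}

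If $f$ and $h$ are coprime and (S1) fails, then the monodromy group of the roots of $f+th$ over the $t$-line is doubly transitive.

\begin{lemma}\label{Nondense}
For every $h$ there is a nonzero polynomial in the coefficients of $f$, of degree $O_{n,d}(1)$, which vanishes whenever $(f,h)$ is $d$-special.
\end{lemma}

\begin{proof}
The $d$-special pairs form a constructible set that depends only on $n$ and $d$. It thus suffices to show, for each fixed $h$, that the corresponding $f$ are not Zariski dense.

For (S1), consider the morphism $\Omega\to\mathbb P^n$ with coordinates
\[
\frac{x^j}{h(x)}-\frac{x'^j}{h(x')},\qquad 0\leq j\leq n.
\]
Any four points of the rational normal curve are linearly independent. So this morphism is well defined and at most two-to-one. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}, the inverse image of a general hyperplane is irreducible. This says that (S1) fails for general $f$.

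Now suppose that (S2) holds with $\deg X=1$. Then $t$ is a linear function of $X$, and $f(x)=q(x)^2-(ux+v)h(x)$ with $\deg q\leq n/2$ and $u,v\in\CC$. The polynomials of this form make up a cone of dimension at most $\lfloor n/2\rfloor+3$. Its monic members form a set of dimension at most $\lfloor n/2\rfloor+2<n$.

Finally, fix $e\geq2$, and consider the variety of triples $(f,X,Y)$ with $\deg X=e$ and $Y^2=f(X)+th(X)$. On this variety we have $\deg Y=ne/2>2e$. Suppose that the projection to $f$ is dominant. Then its differential is surjective at some point. At that point we lift the tangent vectors $1$, $x$ and $x^2$. We obtain polynomials $X_j,Y_j$ with $\deg X_j\leq e$ and
\[
2YY_j=GX_j+X^j\quad(j=0,1,2),\qquad G:=f'(X)+th'(X).
\]
The case $j=0$ shows that $G$ is invertible modulo $Y$. Hence $Y$ divides $X_1-XX_0$ and $X_2-XX_1$. Both have degree at most $2e$, so both vanish. Then $X_2=X^2X_0$, which forces $X_0=0$. We are left with $2YY_0=1$, a contradiction.
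\end{proof}

\begin{lemma}\label{Few special}
The number of $d$-special $\mu$-models is $O(H^{-1}\#\B_\mu)$.
\end{lemma}

\begin{proof}
Fix $A$ and the entries $B_{ij}$ with $i,j<n$. This fixes $h$. The last column $b$ of $B$ ranges over a box whose sides have length $\gg H\mu_1\mu_n\gg H$. We may assume that some $b$ gives a $\mu$-model.

At this $b$, the partial derivatives of the polynomial map $b\mapsto f$ are nonzero multiples of $a_1(x),\dots,a_n(x)$. These polynomials are linearly independent, because the vectors $a(\theta_i)$ form a basis by \eqref{Formula}. So the map is dominant. By Lemma \ref{Nondense}, the special $b$ are zeros of a nonzero polynomial of bounded degree. They therefore make up a proportion $O(H^{-1})$ of the box.
\end{proof}

\section{The auxiliary polynomial}\label{S5}

In this section and the next, we fix a $\mu$-exceptional pair $(A,B)$ and set
\[
L:=H^{1/11}.
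\]
Our aim is to bound the number of integers $|t|\leq L$ for which $(A,B_t)$ is again $\mu$-exceptional.

\subsection{Analytic continuation of the eigenvectors}

\begin{lemma}\label{Analytic}
There is a number $R\asymp H^{39/40}\mu_n^2$ such that $f_t$ has distinct roots for all complex $|t|\leq R$. On this disk the roots $\theta_i(t)$ and the vectors $w_i(t)$ of \eqref{Eigen} may be chosen holomorphic. The $j$th coordinate of $w_i(t)$ has absolute value at most $H^{-3/2}\mu_j^{-1}$.
\end{lemma}

\begin{proof}
Let $u\tp$ be the last row of $U^{-1}$, so that $|u|\ll\mu_n^{-1}$. Then $B_t=U\tp M(t)U$ for the symmetric matrix
\[
M(t):=\diag(\theta_1,\dots,\theta_n)+tuu\tp .
\]
Put $\Delta:=H^{39/40}$, and choose $R\asymp\Delta\mu_n^2$ with $R|u|^2\leq\Delta/10$.

On the circle of radius $\Delta/3$ about $\theta_i$, the resolvent of $M(0)$ has norm at most $3/\Delta$. By the Neumann series, the spectral projector $\Pi_i(t)$ of $M(t)$ attached to this circle is holomorphic for $|t|\leq R$, and $\|\Pi_i(t)-\Pi_i(0)\|\leq3/7$. So the circle encloses exactly one eigenvalue $\theta_i(t)$. These eigenvalues are at least $\Delta/3$ apart, and hence $|f_t'(\theta_i(t))|\geq(\Delta/3)^4$.

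Let $e_i$ be the $i$th standard basis vector. As $\Pi_i(t)$ is symmetric and idempotent, we may take
\[
w_i(t)=\frac{U^{-1}\Pi_i(t)e_i}{\sqrt{e_i\tp\Pi_i(t)e_i}\ \sqrt{f_t'(\theta_i(t))}} .
\]
Here $|e_i\tp\Pi_i(t)e_i-1|\leq3/7$. By \eqref{Inverse}, the $j$th coordinate is $O(\Delta^{-2}\mu_j^{-1})$.
\end{proof}

We call $(t_0,x_0)\in\ZZ^2$ a \emph{solution} if $|t_0|\leq L$, $x_0$ is large, and $(A,B_{t_0})$ is a $\mu$-model of $(f_{t_0},x_0)$. In particular, $f_{t_0}$ is then good. By property (3) of that model, there are constants $\kappa_i$ with $\kappa_i^2=x_0-\theta_i(t_0)$ such that the holomorphic function
\begin{equation}\label{Flat}
\xi(t):=\sum_{i=1}^n\kappa_iw_i(t)\qquad\text{satisfies}\qquad\xi(t_0)\in\ZZ^n .
\end{equation}
We fix such constants for each solution. Using the principal square root, we write
\begin{equation}\label{Signs}
\kappa_i=\omega_i|x_0|^{1/2}\left(1-\frac{\theta_i(t_0)}{x_0}\right)^{1/2},\qquad\omega_i^2=\operatorname{sgn}(x_0).
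\end{equation}
The \emph{type} of the solution is the pair $(\omega,T)$. Here $\omega=(\omega_1,\dots,\omega_n)$, and $T$ is the number of the form $(1.02)^k(n-\frac12)\log H$, with $k\in\ZZ_{\geq0}$, for which
\[
T\leq\log|x_0|<1.02\,T.
\]
By Theorem \ref{Baker}, only $O(\log H)$ types occur.

\subsection{The construction}

\begin{proposition}\label{Auxiliary}
Let $(\omega,T)$ be a type that occurs. There is a nonzero $p\in\ZZ[t]^n$, of degree at most $D$ with $D+1\ll T/\log H$, such that every solution of this type satisfies
\[
|p(t)\cdot\xi(t)|\leq e^{-T/200}\qquad\text{for all complex }|t|\leq2L .
\]
\end{proposition}

\begin{proof}
Put $w(t):=\sum_i\omega_iw_i(t)$. We first check that $w$ has real Taylor coefficients. For a solution of the given type, \eqref{Flat} and \eqref{Signs} give
\[
|x_0|^{1/2}w(t_0)=\left(I-x_0^{-1}A^{-1}B_{t_0}\right)^{-1/2}\xi(t_0),
\]
where the matrix is defined by the binomial series. So $w(t_0)$ is real. For real $t$, complex conjugation permutes the $2^n$ distinct vectors $\sum_i\pm\omega_iw_i(t)$. By continuity, $w(t)$ is real on all of $[-R,R]$.

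Set $\rho:=\log R$ and $\lambda:=\log(R/(2L))$. We have $\rho\asymp\log H$ by Lemma \ref{Count}, and $\lambda\geq0.9\rho$ because $R\gg H^{39/40}$. Let $\mathcal P$ be the set of vectors $p$ with entries $p_j(t)=\sum_{l\geq0}p_{jl}t^l$, where the $p_{jl}$ are integers satisfying
\[
0\leq p_{jl}\leq e^{0.49T}\mu_jR^{-l}.
\]
All of these have degree at most some $D$ with $D+1\ll T/\log H$.

We now bound $\#\mathcal P$ from below. Write $u_+:=\max(u,0)$. For real $u$ we have
\[
\sum_{l\geq0}(u-l\rho)_+\geq\psi(u):=\frac{u_+^2}{2\rho}+\frac{u_+}2,
\]
since the left side is the piecewise linear interpolation of the convex function $\psi$ at the multiples of $\rho$. Jensen's inequality, together with $\prod_j\mu_j\geq1$ and $n\geq5$, gives
\begin{equation}\label{Pigeons}
\log\#\mathcal P\geq\sum_{j=1}^n\psi(0.49T+\log\mu_j)\geq5\psi(0.49T)\geq0.6\,\frac{T^2}\rho+1.2\,T .
\end{equation}

Let $p$ be a member of $\mathcal P$, or a difference of two members. By Lemma \ref{Analytic},
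\begin{equation}\label{Trivial}
|p(t)\cdot w_i(t)|\leq n(D+1)e^{0.49T}H^{-3/2}\qquad(|t|\leq R).
\end{equation}
Thus $|p\cdot w|\leq e^{T/2}$ on this disk. By Cauchy's estimate,
\[
p(t)\cdot w(t)=\sum_{l\geq0}\alpha_l(p)\left(\frac t{2L}\right)^l,\qquad|\alpha_l(p)|\leq e^{T/2-l\lambda},
\]
and the $\alpha_l(p)$ are real. For each $l$ with $l\lambda<1.03T$, we cut the range of $\alpha_l$ into at most $3e^{1.03T-l\lambda}$ intervals of length at most $e^{-0.53T}$. The logarithm of the number of resulting cells is at most
\[
\frac{(1.03T)^2}{2\lambda}+1.03T+O\left(\frac T{\log H}\right)\leq0.59\,\frac{T^2}\rho+1.04\,T .
\]
By \eqref{Pigeons}, two members of $\mathcal P$ lie in the same cell. Let $p\neq0$ be their difference. We have $|\alpha_l(p)|\leq e^{-0.53T}$ for $l\lambda<1.03T$, and the remaining $|\alpha_l(p)|$ add up to at most $2e^{-0.53T}$. Hence
\[
|p(t)\cdot w(t)|\leq e^{-0.52T}\qquad(|t|\leq2L).
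\]

Finally, consider any solution of type $(\omega,T)$. By \eqref{Signs}, $\kappa_i$ differs from $\omega_i|x_0|^{1/2}$ by at most $2H|x_0|^{-1/2}$. Together with \eqref{Trivial}, this shows that for $|t|\leq2L$,
\[
|p(t)\cdot\xi(t)|\leq e^{0.51T}e^{-0.52T}+2n^2(D+1)e^{-0.5T}e^{0.49T}\leq e^{-T/200}.\qedhere
\]
\end{proof}

\section{Integer points along a pencil}\label{S6}

We now fix a type $(\omega,T)$ and the vector $p$ given by Proposition \ref{Auxiliary}. Put $\varphi_i(t):=p(t)\cdot w_i(t)$. These functions are not all zero, because the $w_i(t)$ form a basis. Each solution of the given type has its own function
\[
\varphi(t):=p(t)\cdot\xi(t)=\sum_{i=1}^n\kappa_i\varphi_i(t).
\]
All of these functions lie in one space $W:=\sum_i\CC\varphi_i$, whose dimension is at most $n$.

\subsection{Very large points}

We first show that $\varphi$ vanishes to high order at $t_0$, and then that it is not identically zero.

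\begin{lemma}\label{Order}
The function $\varphi$ of a solution $(t_0,x_0)$ vanishes at $t_0$ to order at least
\[
\nu:=\left\lfloor\frac T{1200n^2\log H}\right\rfloor .
\]
\end{lemma}

\begin{proof}
Write $F:=f_{t_0}$. Let $K=\QQ(\theta)$ with $F(\theta)=0$, and let $\mathcal O$ be its ring of integers. By Lemma \ref{Minor}, the integer
\[
N:=2\left|N_{K/\QQ}\big(h(\theta)F'(\theta)\big)\right|
\]
satisfies $0<N\leq H^{2n^2}$. Put $t=t_0+N^3z$. We claim that $N\xi(t)\in\ZZ[[z]]^n$.

We look for a root of $f_t=F+N^3zh$ of the form $\vartheta=\theta+N^2v$. After division by $N^2F'(\theta)$, the equation $f_t(\vartheta)=0$ expresses $v$ as a polynomial in $z$ and $v$ over $\mathcal O$, each of whose terms is divisible by $z$ or by $v^2$. It therefore has a solution $v\in z\mathcal O[[z]]$. The conjugates of $\vartheta$ are the Taylor series of the $\theta_i(t)$. Both of the series
\[
\frac{f_t'(\vartheta)}{F'(\theta)}\qquad\text{and}\qquad\frac{h(\vartheta)}{h(\theta)}
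\]
lie in $1+4z\mathcal O[[z]]$.

By \eqref{Eigen} and \eqref{Formula}, we have $a(\theta)\tp Aa(\theta)=-h(\theta)F'(\theta)$. Orthogonality then shows that the vectors $\kappa_iw_i(t_0)$ are the conjugates of $\delta\,a(\theta)$, where
\[
\delta:=-\frac{a(\theta)\tp A\,\xi(t_0)}{h(\theta)F'(\theta)}\in N^{-1}\mathcal O .
\]
Using \eqref{Formula} again, we obtain
\[
\xi(t)=\operatorname{Tr}_{K/\QQ}\left(\delta\,a(\vartheta)\left(\frac{f_t'(\vartheta)}{F'(\theta)}\right)^{-1}\left(\frac{h(\vartheta)}{h(\theta)}\right)^{-1/2}\right).
\]
The series $(1+4u)^{-1/2}$ has integer coefficients, and the claim follows.

Thus the coefficient of $(t-t_0)^l$ in $\varphi$ lies in $N^{-3l-1}\ZZ$. By Proposition \ref{Auxiliary} and Cauchy's estimate on $|t-t_0|=1$, its absolute value is at most $e^{-T/200}$. For $l<\nu$ we have $N^{3l+1}<e^{T/200}$, so the coefficient is zero.
\end{proof}

\begin{lemma}\label{Nonzero}
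Suppose that $(f,h)$ does not satisfy \textnormal{(S1)}. If the function $\varphi$ of a solution $(t_0,x_0)$ is identically zero, then $\log|x_0|\ll\log H$.
\end{lemma}

\begin{proof}
Let $V$ be the space of $v\in\CC^n$ with $\sum_iv_i\varphi_i=0$. It is a proper subspace, and it contains the nonzero vector $(\kappa_i)$. By \eqref{Formula}, analytic continuation along loops permutes the $\varphi_i$ up to sign. So $V$ is stable under a group of signed permutation matrices whose image in $S_n$ is doubly transitive.

The orthogonal projector onto $V$ commutes with this group and is not a scalar. Hence its diagonal entries are equal, and its other entries are nonzero and equal up to sign. It follows that $V$ is an eigenspace of a matrix with entries in $\{0,\pm1\}$. There are finitely many such spaces for a given $n$. We conclude that $\sum_i\ell_i\kappa_i=0$, where $\ell$ belongs to a finite set of nonzero vectors of algebraic integers that depends only on $n$.

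By \eqref{Signs}, this relation reads
\[
\sum_{j\geq0}\binom{1/2}j\frac{s_j}{(-x_0)^j}=0,\qquad s_j:=\sum_{i=1}^n\ell_i\omega_i\theta_i(t_0)^j .
\]
The $s_j$ are algebraic integers of bounded degree, and all of their conjugates are $O((2H)^j)$. Let $j$ be the first index with $s_j\neq0$. The roots are distinct, so $j<n$. Taking the norm gives $|s_j|\geq H^{-O(1)}$. The later terms of the series add up to $O((H/|x_0|)^{j+1})$, and therefore $|x_0|\leq H^{O(1)}$.
\end{proof}

\begin{proposition}\label{Huge}
There is a constant $C_1=C_1(n)$ with the following property. If $(f,h)$ does not satisfy \textnormal{(S1)} and $T\geq C_1\log H$, then the solutions of type $(\omega,T)$ have $O(1)$ different values of $t_0$.
\end{proposition}

\begin{proof}
Let $S$ be the compact Riemann surface whose function field is generated over $\CC(t)$ by the $\theta_i(t)$ and the $\sqrt{-h(\theta_i(t))}$. Its degree over the $t$-line is at most $2^nn!$. It is branched only over $\infty$ and the zeros of the discriminant of $f_t$, so its genus is $O(1)$. Since $t=-f(\theta_i)/h(\theta_i)$, each $\theta_i$ has degree $O(1)$ on $S$. By \eqref{Formula}, the poles of the functions in $W$ are bounded by a divisor of degree $O(D+1)=O(T/\log H)$.

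If $C_1$ is large enough, then $\nu\geq2n$ and $\nu\gg T/\log H$, and Lemma \ref{Nonzero} gives $\varphi\neq0$ for every solution. By Lemma \ref{Order}, above each $t_0$ there is a point of $S$ at which a nonzero element of $W$ vanishes to order at least $\nu$. Lemma \ref{Plucker} allows only $O(1)$ such points.
\end{proof}

\subsection{Points of polynomial size}

\begin{proposition}\label{Medium}
There is a constant $d_0=d_0(n)$ with the following property. If $(f,h)$ is not $d_0$-special and $T<C_1\log H$, then the solutions of type $(\omega,T)$ have $O(L^{1/2}H^\eps)$ different values of $t_0$.
\end{proposition}

\begin{proof}
In this range we have $D=O(1)$ and $|x_0|\leq H^{O(1)}$. Consider the product
\[
\prod_{\sigma\in\{\pm1\}^n}\ \sum_{i=1}^n\sigma_i\varphi_i(t)\sqrt{x-\theta_i(t)} .
\]
It is a symmetric polynomial in the $n$ quantities
\[
(x-\theta_i)\varphi_i^2=-\frac{(x-\theta_i)\,\big(p(t)\cdot a(\theta_i)\big)^2}{f_t'(\theta_i)^2\,h(\theta_i)}.
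\]
We multiply it by a bounded power of $\prod_if_t'(\theta_i)^2h(\theta_i)$ to clear denominators. The result is a polynomial $\Phi\in\QQ[t,x]$ of degree at most some $d_0(n)$.

Fix $t$ in the disk with $p(t)\neq0$. The $\varphi_i(t)$ are not all zero, and the functions $\sqrt{x-\theta_i(t)}$ of $x$ are linearly independent over $\CC$. Hence $\Phi\neq0$. On the other hand, for each solution $\varphi(t_0)=p(t_0)\cdot\xi(t_0)$ is an integer of absolute value less than $1$. So $\varphi(t_0)=0$, and thus $\Phi(t_0,x_0)=0$.

Lemma \ref{Curves} gives the required bound for each irreducible factor of $\Phi$ over $\QQ$, except for factors $x-X(t)$ with $X\in\QQ[t]$. Suppose that such a factor passes through a solution, and put
\[
\Psi(t):=f(X(t))+th(X(t)).
\]
If $X$ is nonconstant, then $\Psi$ is not a square in $\CC[t]$, because (S2) fails. If $X$ is constant, then it is a large integer, and $\Psi$ has degree $1$ by Lemma \ref{Minor} (2). In both cases $y^2-\Psi(t)$ is irreducible. Each solution on this factor gives an integer zero $(t_0,y_0)$ of $y^2-\Psi(t)$ with $|y_0|\leq H^{O(1)}$, so Lemma \ref{Curves} applies once more.
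\end{proof}

\section{Proof of Theorem \ref{Main}}\label{S7}

Fix a shape $\mu$ for which a $\mu$-model exists. We first count the $\mu$-exceptional pairs that are not $d_0$-special. Fix $A$ and every entry of $B$ except $B_{nn}$. In $\B_\mu$, this last entry ranges over an interval of length at least $H$, which we cut into intervals of length between $L/2$ and $L$.

Suppose that one of these intervals contains a $\mu$-exceptional pair that is not $d_0$-special. We take it as the pair $(A,B)$ of Sections \ref{S5} and \ref{S6}. Every $\mu$-exceptional pair in the interval then comes from a solution. We sum Propositions \ref{Huge} and \ref{Medium} over the $O(\log H)$ types, and find that the interval contains $O(L^{1/2}H^\eps)$ such pairs.

The $d_0$-special pairs are counted by Lemma \ref{Few special}. Altogether, the number of $\mu$-exceptional pairs is
\[
\ll\left(L^{-1/2}H^\eps+H^{-1}\right)\#\B_\mu\ll H^{m-\frac1{22}+\eps}\prod_{i<j}\frac{\mu_j}{\mu_i},
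\]
where the second estimate is Lemma \ref{Count}.

Now let $f$ be good, and suppose that $y^2=f(x)$ has an integer point with $x_0$ large. By Lemma \ref{Existence}, there is a shape $\mu$ for which $f$ gives at least $\prod_{i<j}\mu_j/\mu_i$ pairs that are $\mu$-exceptional. Different $f$ give different pairs, and there are $O((\log H)^n)$ shapes. After adjusting $\eps$, the number of such $f$ is $O(H^{m-1/22+\eps})$. By Lemma \ref{Reductions}, the other members of $\E_n(H)$ number $O(H^{m-1/20})$. Since $\#\F_n(H)\asymp H^m$, the theorem follows. \qed

\section{Proofs of Corollaries \ref{Trace zero} and \ref{Omitted}}\label{S8}

\begin{proof}[Proof of Corollary \ref{Trace zero}]
Let $n=2g+1$. Suppose that $f\in\E_n(H)$ has $c_1=0$, and let $j$ be an integer with $|j|\leq H$. The roots of $f(x+j)$ have absolute value less than $3H$, so $f(x+j)\in\E_n(3nH)$. This translate determines both $j$ and $f$. By Theorem \ref{Main}, there are $O(H^{m-1-1/23})$ such $f$. The family has $\asymp H^{m-1}$ members.
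\end{proof}

\begin{proof}[Proof of Corollary \ref{Omitted}]
Let $r(f)$ be the number of integers $|\alpha|\leq H^n$ of the form $y^2-f(x)$. For each such $\alpha$ we have $f+\alpha\in\E_n(2H)$. Theorem \ref{Main} therefore gives
\[
\sum_{f\in\F_n(H)}r(f)\leq(2H^n+1)\,\#\E_n(2H)\ll H^{m+n-1/23}.
\]
Hence $r(f)>H^{n-1/46}$ for only $O(H^{m-1/46})$ polynomials $f$. The last assertion holds because there are $\gg H^n/\log H$ primes up to $H^n$.
\end{proof}

\end{document}
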